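# Arrest of collapse and resolution into filaments for the focusing nonlinear Helmholtz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study complex solutions of $-\Delta u-k^2u=|u|^{p-2}u$ in $\mathbb R^N$ for $N\ge3$ and $\frac{2(N+1)}{N-1}\le p<\frac{2N}{N-2}$, without smallness, symmetry or decay assumptions. This range contains the Kerr equation in $\mathbb R^3$. We prove an asymptotic monotonicity formula which bounds the amplitude of a solution in terms of its power alone. We deduce that every entire solution of finite power splits at infinity into linear radiation and finitely many non-radiating filaments along rays. Finally, every function in $L^2(S^{N-1})$, however large, is the incoming radiation amplitude of such a solution.

## 1. Introduction

Monochromatic waves in a self-focusing medium are described by the nonlinear Helmholtz equation
$$-\Delta u-k^2u=|u|^{p-2}u,\qquad x\in\mathbb R^N. \tag{1.1}$$
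The case $N=3$, $p=4$ models laser light in a Kerr medium. Writing $u=e^{ikx_N}\psi$ and dropping $\partial_N^2\psi$ gives the paraxial model, a nonlinear Schrödinger equation in $N-1$ space variables. That model has collapsing solutions when $p\ge\frac{2(N+1)}{N-1}$. Whether the full equation removes the collapse is an old question in nonlinear optics. Its history and the numerical evidence are presented by Baruch, Fibich and Tsynkov [6].

The existing theory of (1.1) concerns special classes of solutions. Small solutions with prescribed free or incoming part were constructed by Gutiérrez [10], Mandel [14] and Gell-Redman, Hassell, Shapiro and Zhang [9]. Radial solutions were studied in [15]. Evéquoz and Weth [8] obtained nonperturbative real solutions by a dual variational method, also for periodic coefficients. For spatially localized nonlinearities, Chen, Evéquoz and Weth [7] found global branches of scattering solutions and identified a priori bounds as the obstacle to treating large incident waves. They proved such bounds for defocusing nonlinearities with small support.

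The solutions in [8, 10] lie in $L^p(\mathbb R^N)$ and satisfy
$$\sup_{R>1}\frac1R\int_{B_R}|u|^2\,dx<\infty. \tag{1.2}$$
Condition (1.2) also admits solutions of another kind, such as the self-trapped beams
$$u(x)=e^{i\beta x_N}w(x'),\qquad -\Delta_{x'}w+(\beta^2-k^2)w=w^{p-1},\quad 0<w\in H^1(\mathbb R^{N-1}),\quad \beta>k. \tag{1.3}$$
A theory for large solutions has to include both. From now on we scale to $k=1$ and assume
$$N\ge3,\qquad q:=\frac{2(N+1)}{N-1}\le p<\frac{2N}{N-2}.$$
We put $c=\frac12-\frac1p$, $\kappa=1-Nc\in(0,1)$, and
$$e(u)=|u|^2+\kappa|u|^p,\qquad \Theta_u(r)=\frac1r\int_{B_r}e(u)\,dx .$$
Solutions are complex-valued and belong to $L^p_{\rm loc}$, so they are of class $C^3$.

**Theorem 1.1.** *For all $\Lambda,\varepsilon>0$ there are $\rho=\rho(N,p,\Lambda,\varepsilon)$ and $C=C(N,p,\Lambda)$ with the following property. If $R\ge4$, $u$ solves (1.1) in $B_R$ and $\Theta_u(R)\le\Lambda$, then*
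$$\Theta_u(r)\le\Theta_u(R)+\varepsilon\quad\text{for }\rho\le r\le R,\qquad\text{and}\qquad \|u\|_{L^\infty(B_{R/2})}\le C .$$

Here $\Lambda$ is arbitrary and the constants do not depend on $R$. In this sense collapse is arrested: however far a wave of given power travels while focusing, its amplitude stays below a bound fixed by that power.

We say that an entire solution has *finite power* if $\mathcal E(u):=\liminf_{R\to\infty}\Theta_u(R)<\infty$. For bounded solutions this is equivalent to (1.2). Let $\mathbb S=S^{N-1}$ and $\hat x=x/|x|$. For $a_\pm\in L^2(\mathbb S)$ we set
$$[a_+,a_-](x)=|x|^{\frac{1-N}2}\big(e^{i|x|}a_+(\hat x)+e^{-i|x|}a_-(\hat x)\big).$$
We write $w\simeq w'$ in a cone $\Gamma$ if $R^{-1}\int_{\Gamma\cap\{1<|x|<R\}}|w-w'|^2\to0$ as $R\to\infty$.

**Theorem 1.2.** *There is $\tau_*=\tau_*(N,p)>0$ with the following property. Let $u$ be an entire solution of (1.1) of finite power. Then $\|u\|_\infty\le C(N,p,\mathcal E(u))$, and there are $g_\pm\in L^2(\mathbb S)$, a finite, possibly empty set $F=\{\omega_1,\dots,\omega_J\}\subset\mathbb S$ and numbers $\tau_j\ge\tau_*$ such that:*

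*(i) In the cone $\Gamma$ over any compact subset of $\mathbb S\setminus F$ we have $u\in L^q(\Gamma)$, $u\simeq[g_+,g_-]$ and $\partial_ru\simeq[ig_+,-ig_-]$.*

*(ii) For every $\varphi\in C(\mathbb S)$,*
$$\lim_{R\to\infty}\frac1R\int_{B_R}e(u)\varphi(\hat x)\,dx=\int_{\mathbb S}(|g_+|^2+|g_-|^2)\varphi\,d\omega+\sum_{j=1}^J\tau_j\varphi(\omega_j).$$
*The right-hand side vanishes when $\varphi$ is linear.*

*(iii) Suppose that $|x_n|\to\infty$, $\hat x_n\to\omega$ and $u(\cdot+x_n)\to U\not\equiv0$ locally uniformly. Then $\omega=\omega_j$ for some $j$, and $U$ is a non-radiating wave guided along $\mathbb R\omega_j$. This means that $U$ is a solution of finite power with $g_\pm(U)=0$ and $F(U)=\{\pm\omega_j\}$. Its two weights are equal and at most $\tau_j$.*

*(iv) $F=\emptyset$ if and only if $u\in L^p(\mathbb R^N)$. If $p>q$, then every $\omega_j$ occurs in (iii), so $F=\emptyset$ if and only if $u(x)\to0$ as $|x|\to\infty$.*

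We call the rays $\mathbb R_+\omega_j$ the *filaments* of $u$. The solutions of (1.1) found in [8, 10] have none, and (1.3) has two. The restriction $p\ge q$ is necessary: for $2<p<q$ the power of (1.3) tends to zero as $\beta\downarrow1$.

**Theorem 1.3.** *For every $g\in L^2(\mathbb S)$ there is an entire solution $u$ of (1.1) of finite power with*
$$g_-=g,\qquad \|g_+\|_2\le\|g\|_2,\qquad \mathcal E(u)+\|u\|_\infty\le C(N,p,\|g\|_2).$$

The total flux through any sphere is zero, so $\|g\|_2^2-\|g_+\|_2^2\ge0$ is the net flux carried away by the filaments. We do not prove that each single filament is outgoing, and we do not classify the profiles in (iii). The medium is homogeneous throughout, so the slab problem of [6] is not covered.

Theorem 1.2 is a stationary counterpart of the weak forms of soliton resolution for Schrödinger equations. We refer to Tao [17], to Jia [12], who proved scattering outside finitely many cones for the $\dot H^{1/2}$-critical equation in dimensions $d\ge5$, and to [11]. The theorems of [12, 17] assume a uniform $H^1$ bound and use a flow with conserved mass. Equation (1.1) has no well-posed flow, and the uniform bound is one of our conclusions.

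The proofs are based on the stress tensor of $u$, which is indefinite because the nonlinearity is focusing. Section 2 collects linear estimates, and Section 3 proves an $\varepsilon$-regularity theorem. In Section 4 we show that the negative part of the tensor disappears in blow-down limits, which are therefore stationary one-dimensional varifolds in the generalized sense (compare [2, 4]). This gives monotonicity up to an error $o(1)$ on each dyadic scale. The main step, in Section 5, is to prevent these errors from accumulating. For this we use convex multipliers that are linear near the filaments, and we prove that the filaments cannot leave the regions of linearity. Such multipliers, and the commutator used in Section 6, are modelled on Yafaev's work on many-body scattering [18]. Theorems 1.2 and 1.3 are proved in Sections 6 and 7.

We write $\nabla^\perp$ for the component of the gradient orthogonal to $x$, $d$ for the distance on $\mathbb S$, $D_\delta(\nu)\subset\mathbb S$ for an open cap, and $\mathcal A_j=\{2^j\le|x|<2^{j+1}\}$. We fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$, and put $\zeta_s(x)=\zeta(|x|/s)$. Constants may always depend on $N$ and $p$.

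## 2. Resolvent estimates and the stress tensor

Let $\mathcal R=(-\Delta-1-i0)^{-1}$, and let $\Phi$ be its convolution kernel. Let $\mathcal B$ be the space with norm $\|f\|_{L^2(B_1)}+\sum_{j\ge0}2^{j/2}\|f\|_{L^2(\mathcal A_j)}$. Its dual $\mathcal B^*$ is normed by $\sup_{R\ge1}R^{-1/2}\|w\|_{L^2(B_R)}$. Put $\mathcal X=L^{q'}+\mathcal B$, so that $\mathcal X^*=L^q\cap\mathcal B^*$. By [1], [13], [10, Theorem 7] and duality,
$$\mathcal R:\mathcal X\to\mathcal X^*\quad\text{is bounded.} \tag{2.1}$$
In particular, if $f$ is supported in a ball of radius $r\ge1$, then
$$\|\mathcal Rf\|_q\le Cr^{1/2}\|f\|_2. \tag{2.2}$$
We also use two facts from [8, Theorem 2.4 and Proposition 2.6]. Every $w\in\mathcal X^*$ with $\Delta w+w=0$, and every $w=\mathcal Rf$ with $f\in C_c^\infty$, satisfies $w\simeq[a_+,a_-]$ in $\mathbb R^N$ for some $a_\pm\in L^2(\mathbb S)$.

If $-\Delta w-w=f$ and $X$ is a real test field, integration by parts gives
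$$\int \operatorname{Re}(\nabla w\otimes\nabla\bar w):DX=\frac14\int|w|^2\Delta\operatorname{div}X+\operatorname{Re}\int f\Big(X\cdot\nabla\bar w+\frac12\bar w\operatorname{div}X\Big). \tag{2.3}$$
The next lemma is a dual form of the Morawetz estimate; compare [16].

**Lemma 2.1.** *Let $G$ be a vector field vanishing in $B_1$, with $x\cdot G=0$ and $|x|^{1/2}G\in L^2$. Then*
$$\|\mathcal R\operatorname{div}G\|_{\mathcal X^*}\le C\||x|^{1/2}G\|_2 .$$
*If $w\in\mathcal X^*$ solves $-\Delta w-w=f+\operatorname{div}G$ with $f\in\mathcal X$, then $w\simeq[a_+,a_-]$ for some $a_\pm\in L^2(\mathbb S)$.*

*Proof.* By duality and density, the inequality follows once we show
$$\int_{|x|>1}|x|^{-1}|\nabla^\perp\mathcal Rf|^2\le C\|f\|_{\mathcal X}^2\qquad\text{for }f\in C_c^\infty .$$
Let $f_1=\psi*f$, where $\hat\psi\in C_c^\infty$ equals $1$ on $B_2$. Then $\|\nabla\mathcal R(f-f_1)\|_2\le C\|f\|_{H^{-1}}\le C\|f\|_{\mathcal X}$. By (2.1), both $w_1=\mathcal Rf_1$ and $\nabla w_1=\mathcal R(\nabla\psi*f)$ have $\mathcal X^*$ norm at most $C\|f\|_{\mathcal X}$. Apply (2.3) to $w_1$ with $X=\zeta_R\nabla\langle x\rangle$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. The term containing $D^2\langle x\rangle$ dominates $\int\zeta_R\langle x\rangle^{-1}|\nabla^\perp w_1|^2$, and all other terms are bounded by $C\|f\|_{\mathcal X}^2$. Now let $R\to\infty$.

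For the second statement, note that
$$R^{-1}\int_{B_R}|[a_+,a_-]|^2\to\|a_+\|_2^2+\|a_-\|_2^2 .$$
Hence the functions having such an expansion form a closed subspace of $\mathcal B^*$. By density it contains $\mathcal R(f+\operatorname{div}G)$. It also contains $w-\mathcal R(f+\operatorname{div}G)$, which solves the homogeneous equation. ∎

**Lemma 2.2.** *Let $K_j=\{|x'|<x_N,\ 2^j\le x_N<2^{j+1}\}$ for $j\ge0$. Then*
$$\|1_{K_i}\mathcal R1_{K_j}\|_{L^{q'}\to L^q}\le C2^{-|i-j|/q}.$$

*Proof.* By (2.1) and symmetry we may assume $i\ge j+3$. For $x\in K_i$ and $y\in K_j$, the number $t=x_N-y_N$ is comparable to $2^i$, and $|x'-y'|\le2t$. Consider convolution in $\mathbb R^{N-1}$ with $\Phi(z,t)\zeta(|z|/2t)$. Its $L^1\to L^\infty$ norm is at most $Ct^{-(N-1)/2}$. By the asymptotics of $\Phi$, its multiplier has the form
$$t^{(N-1)/2}\int e^{it(\langle z\rangle-z\cdot\xi)}b_t(z)\,dz$$
with $b_t$ bounded in $C_c^\infty$. The phase is strictly convex, so the multiplier is bounded by stationary phase. Interpolation gives an $L^{q'}\to L^q$ norm of at most $Ct^{-2/q}$. Hölder's inequality in $x_N$ and $y_N$ then yields the bound $C2^{-2i/q}2^{i/q}2^{j/q}$. ∎

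For Section 7 we also need the equation
$$-\Delta u-u=Q(x)|u|^{p-2}u \tag{2.4}$$
with smooth $Q\ge0$. Its solutions satisfy
$$|\nabla u|^2=|u|^2+Q|u|^p+\tfrac12\Delta|u|^2. \tag{2.5}$$
If $Q\le1$ and $\int_{B_2(y)}(|u|^2+Q|u|^p)\le m$, then $Q|u|^{p-2}$ is bounded in $L^{p/(p-2)}(B_2(y))$. Since $\frac p{p-2}>\frac N2$, elliptic estimates give
$$\|u\|_{C^1(B_1(y))}\le C(m)\|u\|_{L^2(B_2(y))}. \tag{2.6}$$

For solutions of (1.1) we define the *stress tensor*
$$S(u)=\operatorname{Re}(\nabla u\otimes\nabla\bar u)-c|u|^pI .$$
By (2.3) and (2.5),
$$\int S(u):DX=\frac14\int|u|^2\Delta\operatorname{div}X,\qquad \operatorname{tr}S(u)=e(u)+\frac12\Delta|u|^2. \tag{2.7}$$

## 3. Solutions of small power

Let $u$ solve (2.4) in $B_R$, and assume $|x\cdot\nabla Q|\le\kappa Q$. Put $v(r,\omega)=r^{(N-1)/2}u(r\omega)$ and $c_N=\frac14(N-1)(N-3)$. Then
$$v_{rr}+v+r^{-2}(\Delta_{\mathbb S}-c_N)v+Q|u|^{p-2}v=0. \tag{3.1}$$
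We introduce the functions of $r$
$$M=\int_{\mathbb S}|v|^2,\qquad K=\int_{\mathbb S}|v_r|^2,\qquad A=\frac1{r^2}\int_{\mathbb S}\big(|\nabla_{\mathbb S}v|^2+c_N|v|^2\big),$$
$$W=\int_{\partial B_r}Q|u|^p,\qquad W_1=\int_{\partial B_r}(x\cdot\nabla Q)|u|^p,\qquad H=\tfrac12(K+M-A)+\tfrac1pW .$$
From (3.1) we get $\frac12M''=K+A-M-W$ and
$$rH'=A-(N-1)cW+\tfrac1pW_1. \tag{3.2}$$
Therefore $(rH-\frac14M')'=M+\kappa W+\frac1pW_1$. Integrating from $0$ gives
$$H=\Theta+\frac{M'}{4r},\qquad\text{where}\quad r\Theta(r):=\int_0^r\big(M+\kappa W+\tfrac1pW_1\big)\,dt. \tag{3.3}$$
The last integrand lies between $\frac\kappa2(M+W)$ and $\frac32(M+W)$. For $Q\equiv1$ we have $\Theta=\Theta_u$.

**Lemma 3.1.** *There are $\varepsilon_1,r_0>0$ with the following property. If $r_0\le r_1\le R$, $Q\le1$ for $|x|\ge r_1-2$, and $\Theta(R)\le\varepsilon_1$, then $\Theta(r)\le32\,\Theta(R)$ for $r_1\le r\le R$.*

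*Proof.* Let $m(r)=\int_{r-2}^{r+2}(M+W)$ for $r_1\le r\le R-2$. If $m(r)\le1$, then (2.6) gives
$$\sup_{\partial B_r}|u|^2+M+K+|M'|\le Cm(r). \tag{3.4}$$
The Gagliardo–Nirenberg inequality on spheres reads
$$\int_{\partial B_r}|u|^q\le CM^{2/(N-1)}(A+r^{-2}M).$$
Since $p\ge q$, it follows from (3.2) and (3.4) that, for some $\delta_2\in(0,1)$,
$$H'(r)\ge-r^{-3}M(r)\qquad\text{whenever }m(r)\le\delta_2. \tag{3.5}$$
We choose $\delta_1\ll\delta_2$, then $\varepsilon_1\ll\delta_1$, and $r_0\gg1$.

Let $\theta=\Theta(R)>0$ and suppose that the claim fails. Let $r_*\ge r_1$ be the largest radius with $\Theta(r_*)=32\theta$. Then $r_*\le R/32$ and $\Theta\le32\theta$ on $[r_*,R]$. By averaging, there are $a_0\in[r_*,2r_*]$ and $b_0\in[R/4,R/2]$ at which $m\le C\theta<\delta_1$. By (3.3) and (3.4),
$$H(a_0)\ge16\theta-C\theta/r_0,\qquad H(b_0)\le4\theta+C\theta/r_0. \tag{3.6}$$

Let $(a,b)$ be one of the finitely many components of $\{m>\delta_1\}\cap(a_0,b_0)$ on which $m$ reaches $\delta_2$, and put $I=\int_a^b(M+W)$. Since $m(a)=m(b)=\delta_1$, we have
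$$I\ge\delta_2-2\delta_1,\qquad \delta_1(b-a)\le\int_a^bm\le4(I+2\delta_1)\le8I .$$
Moreover $H(a)\le32\theta+C\delta_1/r_0$. Hence (3.3) and (3.4) give
$$b\big(H(b)-H(a)\big)\ge\frac\kappa2I-C\delta_1-\frac{8I}{\delta_1}\Big(32\theta+\frac{C\delta_1}{r_0}\Big)\ge0 .$$
On the rest of $(a_0,b_0)$ we have (3.5). Thus
$$H(b_0)\ge H(a_0)-\int_{a_0}^{b_0}r^{-3}M\ge H(a_0)-C\theta/r_0^2,$$
which contradicts (3.6). ∎

**Lemma 3.2.** *There is $\varepsilon_2>0$ with the following property. Let $u$ solve (2.4) in $B=B_s(x_0)$, where $s\ge4$, $Q\le1$ and $|u|\le a\le1$. Suppose that $\int_{B_r(y)}|u|^2\le\Lambda r$ whenever $B_r(y)\subset B$ and $r\ge1$. If $a^{p-q}\Lambda^{(q-2)/2}\le\varepsilon_2$, then $\|u\|_{L^q(B_{s/4}(x_0))}\le C\sqrt\Lambda$.*

*Proof.* Let $\phi(r)=\sup\{\|u\|_{L^q(B_r(y))}:B_{4r}(y)\subset B\}$. Elliptic estimates give $\phi(r)\le C\sqrt\Lambda$ for $1\le r\le2$. For $r\ge2$ put $\chi=\zeta_r(\cdot-y)$. Then
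$$\chi u=\mathcal R\big(\chi Q|u|^{p-2}u-[\Delta,\chi]u\big),$$
and $\|[\Delta,\chi]u\|_2\le Cr^{-1/2}\sqrt\Lambda$ by Caccioppoli's inequality. Cover $B_{2r}(y)$ by a bounded number of balls of radius $r/2$ centred in it. Then (2.1) and (2.2) give
$$\phi(r)\le Ca^{p-q}\phi(r/2)^{q-1}+C\sqrt\Lambda .$$
The claim follows by induction. ∎

**Proposition 3.3.** *There are $\varepsilon_0,s_0>0$ with the following property. Let $u$ solve (2.4) in $B_s(x_0)$, where $s\ge s_0$, $Q\le1$ and $s|\nabla Q|\le\kappa Q$. If*
$$\theta:=\frac1s\int_{B_s(x_0)}(|u|^2+Q|u|^p)\le\varepsilon_0,$$
*then $\|u\|_{L^\infty(B_{s/8}(x_0))}+\|u\|_{L^q(B_{s/8}(x_0))}\le C\sqrt\theta\le1$.*

*Proof.* Apply Lemma 3.1 in $B_{s/2}(y)$ for $y\in B_{s/2}(x_0)$. This gives $\int_{B_r(y)}(|u|^2+Q|u|^p)\le C\theta r$ for $1\le r\le s/2$. By (2.6), $|u|\le C\sqrt\theta$ in $B_{s/2}(x_0)$, and Lemma 3.2 applies in that ball. ∎

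## 4. Positivity of blow-down limits

Let $\Omega=B_1$ or $\Omega=\mathbb R^N$, and let $r_n\to\infty$. Let $u_n$ be solutions of (1.1) such that, for every compact $Z\subset\Omega$ and large $n$, $u_n$ is defined on $r_nZ$ and $\int_{r_nZ}e(u_n)\le C_Zr_n$. By (2.5), along a subsequence we have weak convergence of measures on $\Omega$:
$$r_n^{N-1}S(u_n)(r_nx)\,dx\rightharpoonup T,\qquad r_n^{N-1}e(u_n)(r_nx)\,dx\rightharpoonup\mu .$$
We call $T$ a *blow-down along* $(r_n)$. By (2.5) and (2.7),
$$\operatorname{div}T=0,\qquad \operatorname{tr}T=\mu,\qquad |T|\le C\mu .$$
Let $\Sigma\subset\Omega$ be the relatively closed set of points having no neighbourhood $O$ on which $\int_{r_nO}|u_n|^p$ stays bounded. Proposition 3.3 gives
$$\mu(\overline B_\rho(x))\ge\kappa\varepsilon_0\rho\qquad\text{if }x\in\Sigma\text{ and }\overline B_\rho(x)\subset\Omega. \tag{4.1}$$

**Proposition 4.1.** *Every blow-down $T$ is positive semidefinite.*

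*Proof.* This is clear outside $\Sigma$, since $S(u)\ge-c|u|^pI$. On $\Sigma$ we use a tangent measure argument of the type found in [5].

We first show that $\mu(Z)=0$ if $Z\subset\Omega$ is compact and $\mathcal H^1(Z)=0$. The projection $Z_i$ of $Z$ to the $i$-th axis is a compact null set. Choose smooth $\psi_l$ with $\psi_l\to0$ uniformly, $0\le\psi_l'\le1$, and $\psi_l'\to1_{Z_i}$ pointwise. Test $\operatorname{div}T=0$ with $\psi_l(x_i)\varphi(x)e_i$ for arbitrary $\varphi\in C_c^\infty(\Omega)$. In the limit we find that the measure $T_{ii}$ vanishes on $\{x_i\in Z_i\}$. Summing over $i$ gives $\mu(Z)=0$.

The set where $\limsup_{\rho\to0}\mu(B_\rho(x))/\rho=\infty$ is $\mathcal H^1$-null [3, Theorem 2.56], and hence $\mu$-null. So $\mu$-almost every $x\in\Sigma$ has finite upper density and is a Lebesgue point of $dT/d\mu$, with a value $P$ of trace one. At such a point the measures $\rho^{-1}\mu(x+\rho\,\cdot)$ converge, along a sequence $\rho\to0$, to a measure $\mu_0$ with $\mu_0(B_s)\le Cs$ for all $s$. By (4.1), $\mu_0\ne0$. Since $\operatorname{div}(P\mu_0)=0$, the measure $\mu_0$ is invariant under translations in the range of $P$. Linear growth therefore forces $\operatorname{rank}P\le1$. A symmetric matrix of rank one and trace one is positive semidefinite. ∎

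We now record the standard consequences of $T\ge0$ and $\operatorname{div}T=0$. Put
$$T^r=T(\hat x,\hat x),\qquad T^\perp=\mu-T^r,\qquad \Theta_T(s)=\mu(B_s)/s .$$
Testing with $\phi(|x|)x$ shows that the image of $T^r$ under $x\mapsto|x|$ is $\Theta_T(r)\,dr$, and that
$$\Theta_T(t)-\Theta_T(s)=\int_{B_t\setminus B_s}|x|^{-1}\,dT^\perp\ge0\qquad(s<t). \tag{4.2}$$
For $\chi\in C^\infty(\mathbb S)$ and $\phi$ vanishing near $0$, testing with $\phi(|x|)\chi(\hat x)\hat x$ gives
$$\int\phi'\chi\,dT^r=-\int\frac{\phi}{|x|}\big(\chi\,dT^\perp+dT(\hat x,\nabla_{\mathbb S}\chi)\big). \tag{4.3}$$
The mixed term satisfies, on any Borel set $E$,
$$|T(\hat x,\nabla_{\mathbb S}\chi)|(E)\le\|\nabla_{\mathbb S}\chi\|_\infty\,\mu(E)^{1/2}\,T^\perp(E)^{1/2}. \tag{4.4}$$

Suppose that $\Theta_T$ is constant on $(s,\infty)$. Then $T^\perp=0$ on $\{|x|>s\}$. By (4.3), $T$ coincides there with a *cone*
$$T_\sigma=\omega\otimes\omega\,dr\,d\sigma(\omega),$$
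where $\sigma$ is a finite measure on $\mathbb S$. Its total mass $|\sigma|$ is the constant value of $\Theta_T$.

Let $h(x)=|x|\chi(\hat x)$ with $\chi$ smooth. We define the flux
$$\Pi_h(T,s)=-\int dT(\nabla h,\nabla\zeta_s)=\int|\nabla\zeta_s|\big(\chi\,dT^r+dT(\hat x,\nabla_{\mathbb S}\chi)\big). \tag{4.5}$$
Thus $\Pi_h(T_\sigma,s)=\int h\,d\sigma$, and $\Pi_{|x|}(T,s)$ is an average of $\Theta_T$ over $[s,2s]$. We define $\Pi_h(u,s)$ in the same way, with $S(u)\,dx$ in place of $T$. By (2.7), for $s<t$,
$$\Pi_h(u,t)-\Pi_h(u,s)=\int(\zeta_t-\zeta_s)D^2h:S(u)+O\Big(\int_{s\le|x|\le2t}|x|^{-3}|u|^2\Big). \tag{4.6}$$
The same identity holds for $T$ without the error term. Hence $\Pi_h(T,\cdot)$ is nondecreasing if $h$ is convex.

## 5. Stability of cones and the monotonicity formula

For a finite set $F\subset\mathbb S$ let $\Gamma_\delta=\{x\ne0:d(\hat x,F)<\delta\}$, which is empty if $F$ is empty. Let $\mathcal H_\delta$ be the set of convex, positively homogeneous functions of degree one which are smooth away from $0$ and satisfy $D^2h=0$ in $\Gamma_\delta$.

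**Lemma 5.1.** *Let $\sigma$ be a finite measure on $\mathbb S$, let $\eta>0$, and let $\delta$ be small depending on $F$. Consider one of the sets*

*(a) $O=\{0<d(\cdot,F)<4\delta\}$;*

*(b) $O=\{0<d(\cdot,F)<4\delta\}\cup D_{\delta/2}(\nu)$, where $d(\nu,F)\ge\delta$.*

*Then there is $h(x)=|x|(1-\delta^2\chi(\hat x))$ in $\mathcal H_\delta$ with*
$$0\le\chi\le C,\qquad|\nabla_{\mathbb S}\chi|\le C/\delta,\qquad\int\chi\,d\sigma\le C\sigma(O)+\eta,$$
*where $C$ is an absolute constant. In case (a), $h=|x|$ outside $\Gamma_{5\delta}$. In case (b), $\chi\ge1/C$ on $D_{\delta/5}(\nu)$.*

*Proof.* Let $Z=\mathbb S\setminus O$, and consider the convex function
$$h_Z(x)=\max_{\omega\in Z}\omega\cdot x=|x|\cos d(\hat x,Z).$$
We have $F\subset Z$ and $d(\cdot,Z)\le5\delta$. If $\omega\in F$ and $d(\hat x,\omega)<2\delta$, then $h_Z(x)=\omega\cdot x$. In case (b), $d(\cdot,Z)\ge\delta/4$ on $D_{\delta/4}(\nu)$. We obtain $h$ by averaging $h_Z$ over rotations, with a smooth density supported sufficiently close to the identity. ∎

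**Proposition 5.2.** *Let $r_n\le s_n$, $r_n\to\infty$ and $s_n/R_n\to0$. Let $u_n$ solve (1.1) in $B_{R_n}$ with $\Theta_{u_n}\le\Lambda$ on $[r_n,R_n]$. Assume that the rescalings along $(r_n)$ converge to a cone $T_\sigma$. Assume also that every blow-down $T$ along scales $t_n\in[r_n,s_n]$ satisfies $\Theta_T\le|\sigma|$. Then every such blow-down equals $T_\sigma$.*

*Proof.* We fix a small $\eta>0$, to be chosen in Step 1, and let $F$ be the set of atoms of $\sigma$ of mass at least $\eta/4$. For all sufficiently small $\delta$, every set $O$ in Lemma 5.1 satisfies $\sigma(O)\le\eta$. Fix such a $\delta$. We say that a blow-down $T$ along scales $t_n\in[r_n,s_n]$ *dominates* if
$$\Pi_h(T,s)\ge\int h\,d\sigma\qquad\text{for all }h\in\mathcal H_\delta\text{ and }s>0 .$$

*Step 1. If $\eta$ is small, depending on $|\sigma|$ but not on $\delta$, and $T$ dominates, then $\Sigma\subset\Gamma_\delta\cup\{0\}$.*

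By scaling it suffices to consider a point $\nu\in\mathbb S$ with $d(\nu,F)\ge\delta$. Take $h$ and $\chi$ from Lemma 5.1(b). In this step $C$ may depend on $|\sigma|$, but not on $\eta$ or $\delta$. We have
$$\Pi_h(T,s)\ge|\sigma|-C\eta\delta^2\qquad\text{for all }s>0. \tag{5.1}$$
By (4.2), $s^{-1}T^\perp(B_{2s}\setminus B_s)\to0$ as $s\to0$. Since $h\le|x|$, (4.4) and (4.5) give $\limsup_{s\to0}\Pi_h(T,s)\le\Theta_T(0^+)$. Therefore
$$\Theta_T(0^+)\ge|\sigma|-C\eta\delta^2,\qquad\int|x|^{-1}\,dT^\perp\le C\eta\delta^2. \tag{5.2}$$
By (4.4), the mixed term $T(\hat x,\nabla_{\mathbb S}\chi)$ has total variation at most $C\sqrt\eta$ on $\{\frac12\le|x|\le2\}$.

Let $m(r)\,dr$ be the image of $\chi\,T^r$ under $x\mapsto|x|$. By (4.3), the variation of $m$ on $(\frac12,2)$ is at most $C\sqrt\eta$. By (5.1),
$$\Pi_{|x|\chi}(T,1)=\delta^{-2}\big(\Pi_{|x|}(T,1)-\Pi_h(T,1)\big)\le C\eta .$$
In view of (4.5), this gives $\int|\zeta'|\,m\,dr\le C\sqrt\eta$. Hence $m\le C\sqrt\eta$ almost everywhere on $(\frac12,2)$. The ball $\overline B_{\delta/10}(\nu)$ projects radially into $D_{\delta/5}(\nu)$, where $\chi\ge1/C$. Consequently
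$$\mu(\overline B_{\delta/10}(\nu))\le C\delta\sqrt\eta+C\eta\delta^2<\kappa\varepsilon_0\delta/10$$
if $\eta$ is small. By (4.1), $\nu\notin\Sigma$.

*Step 2. Every blow-down along scales $t_n\in[r_n,s_n]$ dominates.*

We call a scale $t\ge r_n$ *good* for $u_n$ if
$$\int_{\{t\le|x|\le4t\}\setminus\Gamma_\delta}|u_n|^p\le\sqrt t .$$
For $h\in\mathcal H_\delta$ we have $D^2h:S(u_n)\ge-C_h|x|^{-1}|u_n|^p$, and the left side vanishes in $\Gamma_\delta$. So at a good scale (4.6) gives
$$\Pi_h(u_n,2t)\ge\Pi_h(u_n,t)-C_{h,\Lambda}\,t^{-1/2}. \tag{5.3}$$

Suppose that all scales in $[r_n,t_n)$ are good, and let $T$ be a blow-down along $(t_n)$. We claim that $T$ dominates. If $t_n/r_n$ is bounded along a subsequence, then $T=T_\sigma$. Otherwise, fix $s\le1$ and write $st_n=2^{l_n}r_n'$ with $l_n\in\mathbb N$ and $r_n'\in[r_n,2r_n)$. Summing (5.3) gives
$$\Pi_h(u_n,st_n)\ge\Pi_h(u_n,r_n')-Cr_n^{-1/2}=\int h\,d\sigma+o(1).$$
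This proves the required inequality for $s\le1$. For $s>1$ it follows from the monotonicity of $\Pi_h(T,\cdot)$.

Let $t_n^*$ be the largest $t\in[r_n,s_n]$ such that all scales in $[r_n,t)$ are good. Suppose that $t_n^*<s_n$ along a subsequence, and pass to a blow-down along it. This blow-down dominates. By Step 1, its set $\Sigma$ does not meet the compact set $\{1\le|x|\le8\}\setminus\Gamma_\delta$. Hence all scales in $[t_n^*,2t_n^*]$ are good for large $n$, a contradiction. So $t_n^*=s_n$ for large $n$, and Step 2 follows.

*Step 3. Conclusion.* Let $T$ be a blow-down along scales $t_n\in[r_n,s_n]$. It dominates for every small $\delta$. Letting $\delta\to0$ in (5.2), we get $T=T_{\sigma'}$ with $|\sigma'|=|\sigma|$.

Let $h_\delta$ be the function from Lemma 5.1(a). Let $k$ be homogeneous of degree one, smooth away from $0$, and linear in a conical neighbourhood of each point of $F$. There is $\varepsilon>0$ such that $h_\delta\pm\varepsilon k\in\mathcal H_\delta$ for all small $\delta$. Thus $\int(h_\delta\pm\varepsilon k)\,d(\sigma'-\sigma)\ge0$. Letting $\delta\to0$ gives $\int k\,d(\sigma'-\sigma)=0$. Such functions $k$ are dense in $C(\mathbb S)$, so $\sigma'=\sigma$. ∎

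**Proof of Theorem 1.1.** Suppose that the first assertion fails. Then there are solutions $u_n$ in $B_{R_n}$ and radii $\rho_n\to\infty$ with $\Theta_{u_n}(R_n)\le\Lambda$ and $\Theta_{u_n}(\rho_n)=\Theta_{u_n}(R_n)+\varepsilon$. We take $\rho_n<R_n$ maximal with this property, and we may assume $\Theta_{u_n}(\rho_n)\to\bar\Theta$. Then $\Theta_{u_n}\le\bar\Theta+o(1)$ on $[\rho_n,R_n]$.

Pass to a blow-down along $(R_n)$ in $B_1$. By (4.2) it satisfies $\mu(\overline B_s)\le(\bar\Theta-\varepsilon)s$ for $s<1$. It follows that $\rho_n/R_n\to0$. A diagonal argument also gives scales $s_n$ with
$$s_n/R_n\to0,\qquad s_n/\rho_n\to\infty,\qquad\limsup_n\Theta_{u_n}(s_n)\le\bar\Theta-\varepsilon .$$

Every blow-down along scales $t_n\in[\rho_n,s_n]$ is defined on $\mathbb R^N$. It satisfies $\Theta_T(s)\le\bar\Theta$ for $s\ge1$, and hence for all $s$ by (4.2). Pass to a blow-down along $(\rho_n)$. It also satisfies $\mu(\overline B_1)\ge\bar\Theta$, so $\Theta_T=\bar\Theta$ on $(1,\infty)$. Outside $\overline B_1$ it is therefore a cone $T_\sigma$ with $|\sigma|=\bar\Theta$.

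If $r_n/\rho_n\to\infty$ slowly enough, then $r_n\le s_n$ and the rescalings along $(r_n)$ converge to $T_\sigma$. By Proposition 5.2, so do the rescalings along $(s_n)$. Hence $\liminf_n\Theta_{u_n}(s_n)\ge\bar\Theta$, a contradiction.

For the second assertion let $y\in B_{R/2}$. Then $\Theta_{u(\cdot+y)}(R/2)\le2\Lambda$. The first assertion, with $\varepsilon=1$, bounds $\int_{B_2(y)}e(u)$ in terms of $\Lambda$. Now apply (2.6). ∎

To identify the profiles at infinity we need an anisotropic variant.

**Corollary 5.3.** *Let $r_n\le s_n$ and $r_n\to\infty$, and let $u_n$ be entire solutions with $\Theta_{u_n}\le\Lambda$ on $[r_n,\infty)$. Suppose that the rescalings along $(r_n)$ and $(s_n)$ converge to $T_\sigma$ and $T_{\sigma'}$, respectively. Then*
$$\int|L\omega|\,d\sigma\le\int|L\omega|\,d\sigma'\qquad\text{for every real }N\times N\text{ matrix }L .$$

*Proof.* By continuity we may assume that $L$ is invertible. Replace $S(u)$ by
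$$S^L(u)(y)=|\det L|^{-1}L\,S(u)(L^{-1}y)\,L^{\mathsf T},$$
and replace the blow-downs $T$ by the corresponding measures $T^L$. These are divergence free and positive semidefinite. They satisfy (4.1) on $L\Sigma$ with a constant depending on $L$. Moreover $S^L(u)\ge-C|u\circ L^{-1}|^pI$, and (4.6) holds with $u\circ L^{-1}$ in the error term. These are the only properties used in the proof of Proposition 5.2, so that proposition holds for the transformed tensors.

The cones $T_\sigma$ and $T_{\sigma'}$ become cones of mass $m=\int|L\omega|\,d\sigma$ and $m'=\int|L\omega|\,d\sigma'$. Suppose that $m'<\bar\Theta<m$. Let $\rho_n\in[r_n,s_n]$ be the largest scale at which the flux $\Pi_{|y|}$ of $S^L(u_n)$ equals $\bar\Theta$. Then $s_n/\rho_n\to\infty$. Every blow-down along scales in $[\rho_n,s_n]$ satisfies $\Pi_{|y|}(T^L,s)\le\bar\Theta$ for $s\ge1$, and hence $\Theta_{T^L}\le\bar\Theta$. Along $(\rho_n)$ equality holds at $s=1$, so $\Theta_{T^L}=\bar\Theta$ on $(2,\infty)$. As in the preceding proof, Proposition 5.2 yields $m'=\bar\Theta$, a contradiction. ∎

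## 6. Resolution into radiation and filaments

Let $u$ be an entire solution of finite power $\mathcal E=\mathcal E(u)$. Theorem 1.1, applied about arbitrary centres, gives $\Theta_u(R)\to\mathcal E$ and
$$\|u\|_\infty\le C(\mathcal E),\qquad\int_{B_r(y)}e(u)\le C(\mathcal E)\,r\quad\text{for }y\in\mathbb R^N,\ r\ge1. \tag{6.1}$$
By elliptic estimates, $u,\nabla u,D^2u\in\mathcal B^*$, and $\nabla u$ is bounded.

Every blow-down of $u$ has $\Theta_T\equiv\mathcal E$, so it is a cone. By Proposition 5.2, any two of these cones coincide. Hence the rescalings converge to a single cone $T_\sigma$, and
$$\frac1R\int_{B_R}e(u)\varphi(\hat x)\,dx\to\int\varphi\,d\sigma\qquad\text{for }\varphi\in C(\mathbb S). \tag{6.2}$$
Since $\operatorname{div}T_\sigma=0$ across the origin, $\int\omega\,d\sigma=0$.

Let $\eta_0=\eta_0(N,p)>0$ be a small constant, fixed in the proof of Proposition 6.2. We call $\omega\in\mathbb S$ *regular* if it lies in an open cone $\Gamma$ with
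$$\limsup_{j\to\infty}\|u\|_{L^q(\Gamma\cap\mathcal A_j)}<\infty,\qquad\limsup_{j\to\infty}\big\||u|^{p-2}\big\|_{L^{(N+1)/2}(\Gamma\cap\mathcal A_j)}<\eta_0. \tag{6.3}$$
Note that $(q-2)\frac{N+1}2=q$ and $\frac1{q'}=\frac1q+\frac2{N+1}$.

**Lemma 6.1.** *There is $\tau_*=\tau_*(N,p)>0$ such that $\omega$ is regular in each of the following cases:*

*(a) $\sigma(\{\omega\})<\tau_*$;*

*(b) $p>q$, and $u$ tends to zero at infinity in an open cone containing $\omega$.*

*Proof.* (a) Choose $\rho\le\frac12$ with $\sigma(\overline{D_{2\rho}(\omega)})<\tau_*$. For large $t$, Proposition 3.3 applies in $B_{\rho t}(t\omega)$. It gives $|u|\le1$ in $B_{\rho t/8}(t\omega)$ and an $L^q$ norm of at most $C\sqrt{\tau_*}$ there. We must extend this smallness to a full dyadic length. Put $\alpha_0=\rho/32$ and
$$\phi(\alpha,\ell)=\limsup_{t\to\infty}\|u\|_{L^q(\{\hat x\in D_\alpha(\omega),\ t\le|x|\le e^\ell t\})}.$$
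Then $\phi(\alpha_0,\alpha_0)\le C\sqrt{\tau_*}$.

Let $\alpha\le\alpha_0\le\ell\le1$, and put $E_t=\{\hat x\in D_\alpha(\omega),\ e^{-\ell}t\le|x|\le e^{3\ell}t\}$. This set lies in a ball of radius $C\ell t$. Near $E_t$ the integral of $|u|^p$ stays bounded. Since the rescalings converge to $T_\sigma$, we obtain
$$\int_{E_t}|\nabla^\perp u|^2=o(t),\qquad\int_{E_t}|\partial_ru|^2\le C\ell\tau_*t+o(t).$$
Take a cutoff $\chi=\chi_1(\hat x)\chi_2(\ell^{-1}\log(|x|/t))$ supported in $E_t$, with $\chi_1=1$ on $D_{\alpha/2}(\omega)$ and $\chi_2=1$ on $[0,2]$. Then
$$\ell t\,\|[\Delta,\chi]u\|_2^2\le C\tau_*+o(1).$$
As in Lemma 3.2, (2.1) and (2.2) yield
$$\phi(\alpha/2,2\ell)\le C\phi(\alpha,\ell)^{q-1}+C\sqrt{\tau_*},$$
with $C=C(N,p)$. For small $\tau_*$, finitely many iterations give $\phi(\alpha,1)\le C\sqrt{\tau_*}$ for some $\alpha>0$. This implies (6.3).

(b) By (6.1) and Lemma 3.2, the norms $\|u\|_{L^q(\Gamma\cap\mathcal A_j)}$ are bounded for a smaller cone $\Gamma$. The second norm in (6.3) then tends to zero, because $|u|^{p-q}\to0$. ∎

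Let $F$ be the set of directions that are not regular. By Lemma 6.1(a), $F$ is finite and consists of atoms of $\sigma$ of mass at least $\tau_*$.

**Proposition 6.2.** *Every $\omega\notin F$ lies in an open cone in which $u\in L^q$, $u\simeq[g_+,g_-]$ and $\partial_ru\simeq[ig_+,-ig_-]$, for suitable square integrable functions $g_\pm$.*

*Proof.* Take $h$ from Lemma 5.1(a) for this set $F$. By (6.3) and compactness, $\int_{\{|x|>1\}\setminus\Gamma_\delta}|x|^{-1}|u|^p<\infty$. Since $\Pi_h(u,t)$ is bounded for $t\ge1$, (4.6) gives
$$\int_{\{|x|>1\}\setminus\Gamma_{5\delta}}|x|^{-1}|\nabla^\perp u|^2<\infty\qquad\text{for all small }\delta>0. \tag{6.4}$$

We may assume $\omega=e_N$, and that the cone $\Gamma$ in (6.3) lies in $\{|x'|<x_N\}$. Let $\chi\in C_c^\infty(\Gamma\cap\mathbb S)$ equal $1$ near $\omega$. For $i\in\{1,\dots,N\}$ and $R\ge2t_0$, with $t_0$ large, put
$$k=x_i\chi(\hat x),\qquad\beta=\zeta_R-\zeta_{t_0},\qquad w=\beta\,\nabla k\cdot\nabla u .$$
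Let $\mathcal N'(u)$ denote the real derivative of $z\mapsto|z|^{p-2}z$ at $u$, so that $|\mathcal N'(u)|\le(p-1)|u|^{p-2}$. Differentiating (1.1) gives
$$-\Delta w-w=\mathcal N'(u)w+\operatorname{div}G+f, \tag{6.5}$$
where
$$G=-2\beta\,D^2k\,\nabla u,\qquad f=\Delta(\beta\nabla k)\cdot\nabla u-2\operatorname{div}\big((\nabla k\cdot\nabla u)\nabla\beta\big).$$
Since $D^2k\,x=0$, we have $x\cdot G=0$ and $|G|\le C|x|^{-1}|\nabla^\perp u|$. The support of $\chi$ avoids $F$, so (6.4) bounds $\||x|^{1/2}G\|_2$ uniformly in $R$. Also
$$|f|\le C|x|^{-2}|\nabla u|1_{\{|x|\ge t_0\}}+C|\nabla\beta||D^2u|,$$
so $f$ is bounded in $\mathcal B$ uniformly in $R$.

The function $w$ has compact support in $\Gamma$, so it equals $\mathcal R$ applied to the right side of (6.5). By (6.3), Lemma 2.2 and Young's inequality in $\ell^q$,
$$\|1_\Gamma\mathcal R(\mathcal N'(u)w)\|_q\le C\eta_0\|w\|_q,\qquad C=C(N,p).$$
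We fix $\eta_0$ so that $C\eta_0\le\frac12$. Then (2.1) and Lemma 2.1 bound $\|w\|_q$ uniformly in $R$. From now on we take $R=\infty$. Then $w\in\mathcal X^*$, and $\nabla u\in L^q$ in a cone about $\omega$.

Next we use the following inequality. If $0\le V\le m$ on a unit ball $B$ and $1\le s<\infty$, then
$$\|z\|_{L^s(B)}\le C(m,s)\big(\|\nabla z\|_{L^s(B)}+\|\Delta z+(1+V)z\|_{L^s(B)}\big). \tag{6.6}$$
Indeed, testing $\Delta z+(1+V)z$ with a nonnegative bump function controls the mean of $z$, and Poincaré's inequality controls the rest. With $z=u$ and $V=|u|^{p-2}$, we obtain $u\in L^q$ in a smaller cone.

This applies at every regular direction. So $u\in L^q$ on the cone over $\operatorname{supp}\chi$, and hence $\mathcal N'(u)w\in L^{q'}$. By (6.5) and Lemma 2.1, $w$ has an expansion $w\simeq[\,\cdot\,,\cdot\,]$. Taking $i=1,\dots,N$, we find that in a cone about $\omega$
$$\partial_ru\simeq[ig_+,-ig_-]$$
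for some square integrable $g_\pm$. By (6.4), $\nabla^\perp u\simeq0$ there.

Finally, let $\tilde g_\pm$ be smooth approximations of $g_\pm$. Since $u$ is Lipschitz and lies in $L^q$ in the cone, $V=|u|^{p-2}$ tends to zero at infinity in a smaller cone. There $(\Delta+1+V)[\tilde g_+,\tilde g_-]\simeq0$. Apply (6.6) with $s=2$ to $z=u-[\tilde g_+,\tilde g_-]$, sum over unit balls, and let $\tilde g_\pm\to g_\pm$. This gives $u\simeq[g_+,g_-]$. ∎

**Proof of Theorem 1.2 (completed).** The local amplitudes in Proposition 6.2 are uniquely determined, so they define functions $g_\pm$ on $\mathbb S\setminus F$. By (6.2), $\sigma=(|g_+|^2+|g_-|^2)\,d\omega$ on $\mathbb S\setminus F$. Hence $g_\pm\in L^2(\mathbb S)$, and (i) and (ii) hold with $\tau_j=\sigma(\{\omega_j\})$.

For (iii), put $u_n=u(\cdot+x_n)$. By (6.1), $U$ has finite power. Let $T_{\sigma_U}$ be its cone. If $r_n\to\infty$ slowly enough, the rescalings of $u_n$ along $(r_n)$ converge to $T_{\sigma_U}$. Along $(|x_n|)$ they converge to the translate of $T_\sigma$ by $-\omega$. The tangent cone of this translate at $0$ is $T_{\sigma'}$, where
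$$\sigma'=\sigma(\{\omega\})(\delta_\omega+\delta_{-\omega}).$$
So there are scales $s_n\to\infty$ along which the rescalings converge to $T_{\sigma'}$, and we may take $r_n\le s_n$.

Apply Corollary 5.3 with $L$ the orthogonal projection onto $\omega^\perp$, and then with $L=I$. It shows that $\sigma_U$ is supported in $\{\pm\omega\}$ and that $|\sigma_U|\le2\sigma(\{\omega\})$. Since $\sigma_U$ has barycentre zero,
$$\sigma_U=\tau(\delta_\omega+\delta_{-\omega})\qquad\text{with }\tau\le\sigma(\{\omega\}).$$
By Proposition 3.3, $U\not\equiv0$ implies $\tau>0$. Thus $\omega\in F$, and (ii) applied to $U$ gives (iii).

For (iv), if $F=\emptyset$, then $u\in L^q\cap L^\infty\subset L^p$. Conversely, let $u\in L^p$. Then every direction is regular, by (6.3) if $p=q$ and by Lemma 6.1(b) if $p>q$. Finally, suppose that $p>q$ and that $\omega_j$ does not occur in (iii). Then $u\to0$ at infinity in a cone about $\omega_j$. By Lemma 6.1(b), $\omega_j$ is regular, a contradiction. ∎

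## 7. Existence for arbitrary incoming waves

For a solution of (2.4), with $v$ as in Section 3, we define the amplitudes
$$\alpha_\pm(r)=\tfrac12e^{\mp ir}(v\mp iv_r),\qquad\alpha_\pm^{\rm av}(t)=\frac1t\int_t^{2t}\alpha_\pm(r)\,dr .$$
We write $\langle\alpha,\varphi\rangle=\int_{\mathbb S}\alpha\varphi$. Since $\alpha_\pm'=\mp\frac i2e^{\mp ir}(v_{rr}+v)$, (3.1) gives
$$|\langle\alpha_\pm'(r),\varphi\rangle|\le Cr^{-2}M(r)^{1/2}\|\varphi\|_{C^2}+r^{\frac{1-N}2}\int_{\partial B_r}Q|u|^{p-1}|\varphi(\hat x)|. \tag{7.1}$$
The following lemma shows that filaments do not disturb the weak transport of these amplitudes.

**Lemma 7.1.** *Let $t\ge1$, and let $u$ solve (2.4) in $B_{8t}$, where $Q\le1$ and $|x||\nabla Q|\le\kappa Q$. If $\int_{B_{8t}}(|u|^2+Q|u|^p)\le\Lambda t$, then*
$$|\langle\alpha^{\rm av}_\pm(2t)-\alpha^{\rm av}_\pm(t),\varphi\rangle|\le C(\Lambda)\|\varphi\|_{C^2}\,t^{-1/(4Nq)} .$$

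*Proof.* By (2.5), both averages are bounded in $L^2(\mathbb S)$ by $C(\Lambda)$. So we may assume that $t$ is large and that $\|\varphi\|_{C^2}=1$. Put $\varepsilon=t^{-1/(2Nq)}$. Cover $\{t\le|x|\le4t\}$ by $O(\varepsilon^{-N})$ balls $B_{\varepsilon t/8}(y_i)$ centred in this shell, such that the balls $B_{\varepsilon t}(y_i)$ have bounded overlap.

At most $C(\Lambda)/\varepsilon$ of the larger balls violate the hypothesis of Proposition 3.3. Their radial projections lie in that many caps of radius $C\varepsilon$. We can therefore write $\varphi=\varphi_1+\varphi_2$, where $\varphi_2$ vanishes on these caps and
$$\|\varphi_1\|_2\le C\varepsilon^{(N-2)/2},\qquad|\varphi_2|\le1,\qquad\|\varphi_2\|_{C^2}\le C\varepsilon^{-2}.$$
The contribution of $\varphi_1$ is at most $C\varepsilon^{1/2}$. On each of the remaining small balls, Proposition 3.3 gives $\int Q|u|^{p-1}\le\int|u|^{q-1}\le Ct^{N/q}$. Since $\frac Nq-\frac{N-1}2=-\frac1q$, (7.1) bounds the contribution of $\varphi_2$ by
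$$C\varepsilon^{-2}t^{-1}+C\varepsilon^{-N}t^{-1/q}. \qquad ∎$$

**Proof of Theorem 1.3.** Choose smooth $g_n\to g$ in $L^2(\mathbb S)$ with $\|g_n\|_2\le\|g\|_2$. Fix a smooth nonincreasing function $Q_0>0$ on $[0,\infty)$ with $Q_0=1$ on $[0,1]$, $Q_0(\infty)=0$ and $s|Q_0'(s)|\le\kappa Q_0(s)$. Put $R=4^n$ and $Q(x)=Q_0(2^{-n}|x|)$. We solve (2.4) in $B_R$ with the nonlinear absorbing condition
$$v_r-i\big(1+|u|^{\frac{p-2}2}\big)v=-2ie^{-iR}g_n\qquad\text{at }r=R. \tag{7.2}$$
Below, constants may depend on $\|g\|_2$, but not on $n$.

*Step 1. A bound at the boundary.* We have $p<\frac{2N}{N-2}$ and, equivalently, $\frac{p+2}2<\frac{2(N-1)}{N-2}$. So both nonlinearities are subcritical, and the usual bootstrap shows that weak $H^1$ solutions belong to $C^1(\overline B_R)$. The identity $\operatorname{Im}\int_{\partial B_R}\bar u\,\partial_ru=0$ and (7.2) give
$$\|v(R)-e^{-iR}g_n\|_2^2+\int_{\partial B_R}|u|^{\frac{p+2}2}=\|g_n\|_2^2. \tag{7.3}$$
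Thus, at $r=R$, we have $M\le C$ and $K+W\le C+C\int_{\partial B_R}|u|^p$.

Apply the Gagliardo–Nirenberg inequality on $\partial B_R$ between $H^1$ and $L^{(p+2)/2}$. The condition $p<2+\frac{p+2}{N-1}$ is again equivalent to $p<\frac{2N}{N-2}$. Hence, by (7.3),
$$\int_{\partial B_R}|u|^p\le C(1+A)^\vartheta\qquad\text{with }\vartheta<1 .$$
Since $|M'|\le M+K$, (3.3) yields
$$0\le\Theta(R)\le C(1+A)^\vartheta-\tfrac12A. \tag{7.4}$$
So $\Theta(R)$ and $A(R)$ are bounded independently of $n$.

*Step 2. Existence.* Regard $H^1(B_R)$ as a real Hilbert space. The weak form of (2.4), (7.2) is $u-\mathcal K(u)=u_0$, where $\mathcal K$ is compact and odd and $u_0$ depends linearly on $g_n$. Step 1 also applies with $\lambda g_n$ in place of $g_n$, for $0\le\lambda\le1$. Together with the equation tested with $\bar u$, it bounds all solutions of $u-\mathcal K(u)=\lambda u_0$ in $H^1(B_R)$. By Borsuk's theorem, the Leray–Schauder degree of $I-\mathcal K$ on a large ball is odd. Hence there is a solution $u_n$ for $\lambda=1$.

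*Step 3. Bounds at all radii.* For $\lambda>0$, the function $\lambda u_n$ solves (2.4) with coefficient $\lambda^{2-p}Q$, and $\Theta$ is multiplied by $\lambda^2$. Fix $\lambda$ independent of $n$ with $\lambda^2\Theta(R)\le\varepsilon_1$. There is $C_1$ such that $\lambda^{2-p}Q\le1$ for $|x|\ge C_12^n-2$. By Lemma 3.1, $\Theta\le C$ on $[C_12^n,R]$. Since $r\Theta(r)$ is nondecreasing, $\Theta\le C$ on $[2^n,R]$. In $B_{2^n}$ the function $u_n$ solves (1.1), so Theorem 1.1 gives
$$\int_{B_r}(|u_n|^2+Q|u_n|^p)\le Cr\quad\text{for }1\le r\le R,\qquad\|u_n\|_{L^\infty(B_{2^{n-1}})}\le C. \tag{7.5}$$
A subsequence converges in $C^1_{\rm loc}$ to an entire solution $u$ of (1.1) with $\mathcal E(u)+\|u\|_\infty\le C$.

*Step 4. Identification of the amplitudes.* Let $\alpha^n_\pm$ be the amplitudes of $u_n$, and let $\varphi\in C^\infty(\mathbb S)$. Put $b_n=\frac12|u_n|^{(p-2)/2}v_n$ at $r=R$. By (7.2),
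$$\alpha_-^n(R)=g_n-e^{iR}b_n,\qquad\alpha_+^n(R)=e^{-iR}\big(v_n(R)-e^{-iR}g_n+b_n\big).$$
Split $\mathbb S$ according to whether $|u_n|\le\lambda$. By (7.3),
$$\|b_n\|_{L^1(\mathbb S)}\le C\lambda^{(p-2)/2}+C\lambda^{-1}R^{(1-N)/2}\qquad\text{for all }\lambda>0 .$$
So $b_n\to0$ in $L^1(\mathbb S)$. Using (7.3) once more, we obtain
$$\langle\alpha^n_-(R),\varphi\rangle\to\langle g,\varphi\rangle,\qquad\limsup_n|\langle\alpha^n_+(R),\varphi\rangle|\le\|g\|_2\|\varphi\|_2. \tag{7.6}$$

On the shell $E=\{R/8\le|x|\le R\}$ we have $\sup_EQ\to0$. We claim that
$$R^{\frac{1-N}2}\int_EQ|u_n|^{p-1}\to0 .$$
For $p\ge3$ this follows from (7.5), $N\ge3$ and the inequality $Q|u|^{p-1}\le Q^{1/(p-2)}(|u|^2+Q|u|^p)$. For $p<3$, Hölder's inequality and (7.5) bound the expression by $CR^{1-(N-1)(p-2)/2}\le C/R$.

By (7.1), it follows that (7.6) also holds with the average $\alpha_\pm^{n,\rm av}(R/8)$ in place of $\alpha^n_\pm(R)$. Now sum Lemma 7.1 over the dyadic scales from $t=2^j$ to $R/16$, and let $n\to\infty$. For the amplitudes of $u$ this gives
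$$|\langle\alpha_-^{\rm av}(2^j)-g,\varphi\rangle|\le C_\varphi2^{-j/(4Nq)},\qquad|\langle\alpha_+^{\rm av}(2^j),\varphi\rangle|\le\|g\|_2\|\varphi\|_2+C_\varphi2^{-j/(4Nq)} .$$
If $\varphi$ is supported away from the finite set $F$ of $u$, Theorem 1.2(i) gives $\langle\alpha_\pm^{\rm av}(2^j),\varphi\rangle\to\langle g_\pm,\varphi\rangle$. Such $\varphi$ are dense in $L^2(\mathbb S)$. Hence $g_-=g$ and $\|g_+\|_2\le\|g\|_2$. ∎
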